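\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lem}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\dA}{\mathbb A}
\newcommand{\dC}{\mathbb C}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dT}{\mathbb T}
\newcommand{\p}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
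\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sP}{\mathscr P}
\newcommand{\sW}{\mathscr W}
\newcommand{\bE}{\mathbf E}
\newcommand{\bM}{\mathbf M}
\newcommand{\bb}{\mathbf b}
\newcommand{\rH}{\mathrm H}
\newcommand{\rU}{\mathrm U}
\newcommand{\ru}{\mathrm u}
\newcommand{\LT}{\mathcal{LT}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\con}{\mathbin{\lrcorner}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}

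\begin{document}

\title{A $p$-adic Waldspurger formula for $\rU(n)\times\rU(n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11G40; Secondary: 11F67, 11G18, 14C25, 14F30}

\begin{abstract}
We prove a $p$-adic Waldspurger formula for $\rU(n)\times\rU(n+1)$ for every $n$. The normal derivatives of a holomorphic form on a unitary Shimura variety along a special divisor are interpolated by a $p$-adic analytic family. In positive weight, the spectral components of this family are square roots of central Rankin--Selberg $L$-values. We show that in weight zero the family is overconvergent, and that its de Rham class computes the Bloch--Kato logarithm of the arithmetic diagonal cycle. No ordinarity is assumed, and bad reduction is allowed. The case $n=1$ is the formula of Bertolini--Darmon--Prasanna and Liu--Zhang--Zhang for Heegner points. We deduce a criterion, in terms of a single central $L$-value, for almost all diagonal cycles in a Hida family to be nontrivial.
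\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the \emph{arithmetic diagonal cycle} of Gan--Gross--Prasad \cite{GGP}, which lives on the product of two unitary Shimura varieties of dimensions $n-1$ and $n$. We prove a \emph{$p$-adic Waldspurger formula} for it in every rank. The formula expresses the $p$-adic Abel--Jacobi image of the cycle as a value of a $p$-adic $L$-function outside its range of interpolation. Inside that range, the function interpolates square roots of central $L$-values for $\GL(n)\times\GL(n+1)$.

When $n=1$ the cycle is a Heegner divisor. In that case the formula goes back to Rubin \cite{Rub} for CM elliptic curves, and was proved by Bertolini--Darmon--Prasanna \cite{BDP} on modular curves and by Liu--Zhang--Zhang \cite{LZZ} on all Shimura curves. Analogues have been obtained for some orthogonal groups of small rank, starting with the work of Darmon--Rotger \cite{DR} on triple products; see also \cite{LZ}. For unitary groups of higher rank, square-root $p$-adic $L$-functions of the relevant kind were constructed by Harris \cite{Har} and, in five variables for $n=2$, by Harris--Hsieh--Yamana \cite{HHY}. To our knowledge, their relation with cycles was not known for any $n\geq2$. Such a relation is of interest because, under suitable hypotheses, a nonzero Abel--Jacobi image forces the Bloch--Kato Selmer group to have rank one \cite{LTXZZ}; see also \cite{LS,Liu}. A different formula, which relates the $p$-adic height of the cycle to a cyclotomic derivative in the ordinary case, is due to Disegni--Zhang \cite{DZ}.

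Our proof has three steps. First, a special divisor in a ball quotient has a canonical Euler vector field on its formal neighborhood, and this field is linear both in complex coordinates and in Serre--Tate coordinates. With the Mellin transform of \cite{LZZ}, this interpolates the normal derivatives themselves, with no holomorphic or ordinary projection. Second, we show that the limit in weight zero is overconvergent, by an estimate in the spirit of \cite{AI,GPR}. Third, we identify its cohomology class. As in \cite{BDP,DR}, the point is that a depleted form has a primitive on the ordinary locus. We use the functoriality of Hyodo--Kato cohomology in place of Coleman integration, so that no semistable model is needed.

We work with projective Shimura varieties and trivial coefficients, at primes that split in the CM extension. We prove the formula in square-root form, for each test vector; unlike \cite{LZZ}, we do not divide by an interpolation of the local periods at the bad places.

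\subsection{Holomorphic forms and $p$-adic diagonal periods}

Fix a prime $p$, put $C=\dC_p$, and fix an isomorphism $\iota\colon C\xrightarrow{\sim}\dC$. Let $E\subset C$ be a CM field with maximal totally real subfield $F\neq\dQ$. We assume that every $p$-adic place of $F$ splits in $E$. Let $\fP$ and $\p$ be the places of $E$ and $F$ given by the inclusion in $C$. Let $O$ be the ring of integers of $F_\p=E_\fP$, with uniformizer $\varpi$ and residue cardinality $q$. The extension $F_\p/\dQ_p$ is arbitrary.

Let $n\geq1$, and let $V_n$ be a hermitian space over $E$ that has signature $(n-1,1)$ at the place given by $\iota$ and is positive definite at the other archimedean places. Put $V_{n+1}=V_n\oplus Ee_n$ with $(e_n,e_n)=1$, and $H=\rU(V_n)\subset G=\rU(V_{n+1})$. We have a morphism
\[i\colon Y\to X\]
of towers of projective Shimura varieties over $E$, of dimensions $n-1$ and $n$. Its graph is the diagonal cycle $\Delta$, of codimension $n$ in $Y\times X$.

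Fix a finite set $S$ of finite places of $F$, containing the $p$-adic ones and those where the data are ramified. Levels are taken hyperspecial outside $S$, and $G_S,H_S$ denote the products of the local groups over $S$. We write $\rH^j(X)$ and $\rH^j(Y)$ for de Rham cohomology over $C$, in the colimit over levels. By $p$-adic Hodge theory they are Weil--Deligne representations of a finite extension $L$ of $F_\p$, fixed in \S\ref{ss:igusa}. Let $\dT_G$ and $\dT_H$ be the Hecke algebras at the split places outside $S$.

\begin{definition}
A system of Hecke eigenvalues is \emph{generic} if, at some split place $v\notin S$, no two of its Satake parameters have ratio equal to the residue cardinality of $v$. An automorphic representation is \emph{generic} if its eigensystem is.
\end{definition}

Throughout, $\pi$ is a generic automorphic representation of $G(\dA)$ that is unramified outside $S$ and generated by holomorphic $n$-forms. We identify it with the corresponding irreducible $G_S$-subrepresentation of $\rH^0(X_C,\Omega^n)$. Put
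\[M_\pi=\Hom_{G_S\times\dT_G}(\pi,\rH^n(X)).\]
The inclusion of $\pi$ is a distinguished vector $m_\pi\in\Fil^nM_\pi$. Let $\fm$ be a generic eigensystem of $\dT_H$. For $f\in\pi$, the $p$-adic Abel--Jacobi image of $\Delta$ gives an extension
\begin{equation}\label{eq:extension}
0\to\rH^{n-1}(Y)_\fm\to\bE(f)\to M_\pi\to0
\end{equation}
of filtered Weil--Deligne representations; see \S\ref{ss:aj}. Since $\Fil^n\rH^{n-1}(Y)=0$, the vector $m_\pi$ has a unique lift $\tilde m_\pi\in\Fil^n\bE(f)$.

\begin{definition}[$p$-adic diagonal period]\label{de:period}
A Weil--Deligne representation $Q$ is \emph{non-exceptional} if $\Hom(M_\pi,Q)=\Ext^1(M_\pi,Q)=0$. In this case every morphism $\ell\colon\rH^{n-1}(Y)_\fm\to Q$ of Weil--Deligne representations has a unique extension $\tilde\ell$ to $\bE(f)$, and we put
\[\sP(f,\ell)=\tilde\ell(\tilde m_\pi)\in Q.\]
If $\rH^{n-1}(Y)_\fm$ is itself non-exceptional, we put $\sP(f)=\sP(f,\mathrm{id})$.
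\end{definition}

Thus $\sP(f)$ compares the splitting of \eqref{eq:extension} by the Hodge filtration with the splitting by Frobenius. It is the Bloch--Kato logarithm of the Abel--Jacobi class of $\Delta$, contracted with $f$. For $n=1$ it is the $p$-adic logarithm along $f$, evaluated at CM points.

\subsection{A square-root $p$-adic Rankin--Selberg $L$-function}

Let $\cN$ be the conormal bundle of $Y$ in $X$, and put $\sA_k=\rH^0(Y_C,\Omega^{n-1}\otimes\cN^{k})$. In \S\ref{ss:operators} we define $H_S$-equivariant maps
\[D_k\colon\rH^0(X_C,\Omega^n)\to\sA_k\qquad(k\geq1).\]
On the complex ball, where $Y$ is given by $w_n=0$, the map $D_k$ is $(\partial/\partial w_n)^{k-1}$ followed by restriction.

Choose a basis $e_0,\dots,e_{n-1}$ of $V_n\otimes_EE_\fP$. Then $H(F_\p)=\GL_n(F_\p)$ and $G(F_\p)=\GL_{n+1}(F_\p)$, with rows and columns indexed from $0$. Let $N_H\subset N_G$ be the unipotent radicals of the stabilizers of the line $F_\p e_0$. Put $\ang a=\diag(a,1,\dots,1)$, and let $\ru(b)\in N_G$ be the unipotent matrix with the single off-diagonal entry $b$ in position $(0,n)$. Let $\psi$ be the additive character of $F_\p$ of conductor $O$ specified in \S\ref{ss:action}.

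\begin{definition}[Test vector]
A vector $f$ fixed by $N_G(O)$ is \emph{stable} if $\sum_{b\in\varpi^{-1}O/O}\ru(b)f=0$. A \emph{test vector} is a stable vector of $\pi$ fixed by $\ang{O^\times}$. Let $\eps$ be a character of $O^\times$ of finite order, extended by zero to $O$, and write it as a finite sum $\eps(x)=\sum_{b\in F_\p/O}c_b\psi(bx)$. The \emph{twist} of a stable vector $f$ is $f_\eps=\sum_bc_b\ru(b)f$.
\end{definition}

Let $\sW$ be the rigid analytic curve over $C$ of locally $F_\p$-analytic characters of $O^\times$ \cite{ST}. Let $\sM$ be the Banach space of $(n-1)$-forms on the Igusa tower of $Y$, at a tame level fixing $f$. It contains the $N_H(O)$-invariant elements of every $\sA_k$ of that tame level. An element of $\sM$ has \emph{weight} $\kappa$ if $\ang a$ acts on it by $\kappa(a)$ for $a\in O^\times$.

\begin{theorem}[$p$-adic $L$-function]\label{th:function}
Let $f$ be a test vector. There is a unique rigid analytic function $\sL(f)\colon\sW\to\sM$ such that
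\[\sL(f)(x^k\eps)=D_k(f_\eps)\]
for all $k\geq1$ and all $\eps$ of finite order. Its value at $\kappa$ has weight $\kappa$. If $\sigma\subset\sA_k$ is a generic automorphic representation and $\varphi\in\sigma$, then
\[
\bigl|(\sL(f)(x^k\eps),\varphi)\bigr|^2
=\frac{c_S\,\Gamma(k)\Gamma(k+1)}{2^{b(\pi,\sigma)}}\cdot
\frac{L^S(1/2,\pi\times\sigma^\vee)}{L^S(1,\pi,\Ad)L^S(1,\sigma,\Ad)}\cdot I_S(f_\eps,\varphi).
\]
Here $(\;,\;)$ is the Petersson product formed via $\iota$, the integer $b(\pi,\sigma)$ is the total number of cuspidal summands in the base changes of $\pi$ and $\sigma$, the constant $c_S>0$ depends only on $V_n$, $S$ and the measures, and
\[I_S(f_\eps,\varphi)=\int_{H_S}(hf_\eps,f_\eps)\overline{(h\varphi,\varphi)}\,dh.\]
\end{theorem}

So $\sL(f)$ is a square-root $p$-adic $L$-function for all $\sigma$ at once. Scalar-valued functions on Hida families are obtained from it in \S\ref{s:hida}.

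\subsection{The formula in weight zero}

Characters of finite order lie outside the range of interpolation. Let $Y_m^\dagger$ be the Igusa variety of level $\varpi^m$. It is an affinoid in a finite level of $Y$, and we give it the induced overconvergent structure. Write $\res$ for restriction to it, preceded by averaging down to that level.

\begin{theorem}[$p$-adic Waldspurger formula]\label{th:formula}
Let $f$ be a test vector, let $\eps$ be a character of finite order, and let $m$ be sufficiently large. Then $\sL(f)(\eps)$ is an overconvergent form on $Y_m^\dagger$. Moreover, let $\fm$ be a generic eigensystem, and let $\ell\colon\rH^{n-1}(Y_m^\dagger)_\fm\to Q$ be a morphism of Weil--Deligne representations with $Q$ non-exceptional. Then
\[\ell\bigl[\sL(f)(\eps)\bigr]=\sP(f_\eps,\ell\circ\res).\]
\end{theorem}

\begin{remark}\label{re:exceptional}
There is no hypothesis on $\pi_\p$. The hypothesis on $Q$ holds in the following cases.
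\begin{enumerate}
\item For all $\eps$ outside a finite set depending only on $\pi$, one may take for $Q$ the whole $\eps$-eigenspace of $\rH^{n-1}(Y_m^\dagger)_\fm$, which contains the $\fm$-component of $[\sL(f)(\eps)]$. See Lemma \ref{le:igusa}(2).
\item If $M_\pi$ has the weight-monodromy property, then every $Q$ that is pure of weight $n-1$ is non-exceptional, because $M_\pi^\vee\otimes Q$ is pure of weight $-1$. This property holds when $\pi_\p$ is unramified, by Katz--Messing. It always holds when $n=1$, and the theorem is then the unitary version of the identity in \cite[\S4.3]{LZZ} from which the main formula of that paper is deduced.
\end{enumerate}
The theorem concerns the part of the cohomology of $Y$ that survives on the Igusa tower. For $n\geq2$, it says nothing about representations of $H$ that are supercuspidal at $\p$.
\end{remark}

At a prime of good reduction the formula becomes explicit. Let $Y^\circ$ be a level of $Y$ that is hyperspecial at $\p$, so that $Y_0^\dagger$ is its ordinary locus. By Lemma \ref{le:igusa}(3), the space $\rH^{n-1}(Y^\circ)_\fm$ is the summand of Frobenius weight $n-1$ in $\rH^{n-1}(Y_0^\dagger)_\fm$. We extend functionals on it by zero on the other summands. It is stable under the canonical lift $\Fr$ of Frobenius.

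\begin{theorem}[Good reduction]\label{th:good}
Suppose that $\pi_\p$ is unramified, with Satake parameters $\alpha_0,\dots,\alpha_n$. Let $f\in\pi$ be fixed by $\GL_{n+1}(O)$ and by the level of $Y^\circ$, and consider the test vector
\[f^\flat=f-q^{-1}\sum_{b\in\varpi^{-1}O/O}\ru(b)f.\]
Let $\sigma$ be a generic automorphic representation contributing to $\rH^{n-1}(Y^\circ)$, with eigensystem $\fm$. Let $\eta\neq0$ be a functional on $\rH^{n-1}(Y^\circ)_\fm$ that is an eigenvector of $\Fr^*$. Then the Satake parameters $\beta_0,\dots,\beta_{n-1}$ of $\sigma_\p$ can be ordered so that the eigenvalue is $q^{(n-1)/2}\beta_0^{-1}$, and
\[
\eta\bigl[\sL(f^\flat)(\mathbf 1)\bigr]=\mathcal E_\p\cdot\eta(\sP(f)),\qquad
\mathcal E_\p=\frac{\prod_{i=0}^{n}(1-q^{-1/2}\alpha_i/\beta_0)}{\prod_{j=1}^{n-1}(1-q^{-1}\beta_j/\beta_0)}\neq0.
\]
\end{theorem}

Every slope is allowed here. For $n=1$, the factor $\mathcal E_\p$ is the Euler factor of \cite{BDP}. Our last result uses Theorem \ref{th:formula} at arbitrarily ramified characters. Hida families and their members are defined in \S\ref{s:hida}.

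\begin{corollary}[Nonvanishing]\label{co:nonvanishing}
Suppose that $F_\p=\dQ_p$. Consider a Hida family having a generic member $\sigma$ of positive weight such that $\sigma_\p$ is an irreducible principal series, $\Hom_{H_S}(\pi,\sigma)\neq0$, and
\[L(1/2,\pi\times\sigma^\vee)\neq0.\]
Then for all but finitely many points $y$ of the family whose weight has finite order, the $(\pi,\fm_y)$-component of $\Delta$ has nonzero $p$-adic Abel--Jacobi image. In particular, it is nonzero in the Chow group.
\end{corollary}

\subsection{Notation and conventions}\label{ss:notation}

\begin{itemize}
\item $\dA$ is the ring of ad\`eles of $F$. Groups act on forms on the left, by right translation. We put $t=\ang\varpi$ and $M_H=\GL_1\times\GL_{n-1}$.
\item $\LT$ is the Lubin--Tate group of $\varpi$. We fix a generator $\nu$ of the $O$-module $\Hom(\LT,\widehat{\mathbf G}_m)$ over $O_C$. If $F_\p=\dQ_p$, we take $\varpi=p$, $\LT=\widehat{\mathbf G}_m$ and $\nu=\mathrm{id}$.
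\item A vector field $\theta$ acts on a form $\xi$ by the Lie derivative $\theta\xi$. Contraction is written $\theta\con\xi$.
\item $L$-functions are those of the base changes to $E$, and $L^S$ omits $S$ and the archimedean places.
\item We use the following consequences of the endoscopic classification \cite{Mok,KMSW,CZ} and of the Ramanujan conjecture for regular algebraic conjugate self-dual representations \cite{Car}. A generic cohomological automorphic representation of $G$ or $H$ is everywhere tempered and has multiplicity one. Its eigensystem determines its components at the split places and outside $S$. A generic eigensystem occurs in the cohomology of $X$ or $Y$ only in the middle degree.
\end{itemize}

\section{Arithmetic of unitary Shimura varieties}

This section contains the geometry behind the function $\sL(f)$. We recall the Igusa tower in \S\ref{ss:igusa} and construct the action of $\LT^n$ on it in \S\ref{ss:action}. The operators $D_k$ are defined in \S\ref{ss:operators} and interpolated in \S\ref{ss:mellin}. The main technical result is Proposition \ref{pr:overconvergent}.

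\subsection{Igusa towers}\label{ss:igusa}

Choose a set $\Sigma\ni\fP$ containing one place of $E$ above each $p$-adic place of $F$. Let $\Phi$ be the CM type of embeddings $E\to C$ that induce a place in $\Sigma$. Choose a finite extension $L/F_\p$ containing all conjugates of $E$, with uniformizer $\varpi_L$, and an abelian scheme $A_0$ over $O_L$ with complex multiplication by $O_E$ and a prime-to-$p$ polarization, such that no element of $\Phi$ occurs in $\Lie A_0$.

We normalize the Shimura data as in \cite[\S\S3--4]{RSZ}. Then $X_L$ is the fiber over $A_0$ of the moduli space considered there. It classifies polarized abelian schemes $A$ of dimension $(n+1)[F:\dQ]$ with an $E$-action up to isogeny, such that the given embedding $E\subset C$ occurs once in $\Lie A$ and the other elements of $\Phi$ do not occur. The level structure is put on the space of $E$-linear maps from the Tate module of $A_0$ to that of $A$. The same applies to $Y$, and $i(A)=A\times A_0$.

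For a level that is hyperspecial at $\p$ and arbitrary elsewhere, this moduli problem gives a model $\cX$ over $O_L$; compare \cite[\S III.4]{HT}. On it, the $p$-divisible group of $A$ is \'etale at the places in $\Sigma\setminus\{\fP\}$, and
\[\cG=A[\fP^\infty]\otimes_O(\mathrm T_\fP A_0)^{-1}\]
is a one-dimensional $O$-divisible group of height $n+1$. Level structures at $\p$ on the generic fiber are those of $\cG$. The model is smooth, by the theorems of Serre--Tate and Lubin--Tate. It is projective, because a toric part in a degeneration would make every embedding of $E$ occur in $\Lie A$.

Let $\cH$ be the part of the relative de Rham cohomology $\rH^1(A)$ on $X$ where $E$ acts through $E\subset C$. It is a flat bundle of rank $n+1$. Its Hodge filtration is a line $\omega$, which extends to $\cX$ as $(\Lie\cG)^\vee$, and the Kodaira--Spencer map identifies the tangent bundle of $X$ with $\Hom(\omega,\cH/\omega)$.

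The bundle $\omega$ is ample on $\cX$. Indeed, flat line bundles are numerically trivial, so on the generic fiber the determinant of the Hodge bundle of $A$ is numerically equivalent to $\omega^2$. This equivalence specializes, and that determinant is ample. The ordinary locus of the special fiber is the nonvanishing locus of the Hasse invariant $\Ha$, a section of $\omega^{q-1}$, so it is affine.

Let $\fX_0$ be the ordinary locus in the formal completion of $\cX$. The \emph{Igusa tower} $\fX_\infty\to\fX_0$ is the $O^\times\times\GL_n(O)$-torsor of frames
\[0\to\LT\to\cG\to(F_\p/O)^n\to0,\]
and $\fX_m$ is its quotient of level $\varpi^m$. For $r\geq m$, put
\[K_{m,r}=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\GL_{n+1}(O):\ a\equiv1,\ d\equiv1\bmod\varpi^m,\ c\equiv0\bmod\varpi^r\right\},\]
with diagonal blocks of sizes $1$ and $n$. At level $K_{m,r}$, consider the locus in $X_L$ where $\cG$ is ordinary and $e_0$ generates the connected part of $\cG[\varpi^r]$. It is open and closed in the ordinary locus. A generator of the Tate module of $\LT$ identifies it with the generic fiber of $\fX_m$ over $L(\LT[\varpi^m])$. We denote it, with the induced dagger structure, by $X_m^\dagger$. It does not depend on $r$. We use the analogous notation for $Y$.

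The completion of $\fX_\infty$ at a closed geometric point is $\LT^n$, with Serre--Tate coordinates $z_1,\dots,z_n$, and $\fY_\infty$ is given by $z_n=0$. Put $s_i=\log\nu(z_i)$. The frame gives a basis $\omega_\can$ of $\omega$ with $\omega_\can^{q-1}\equiv\Ha$. By Katz \cite[\S4.3]{Kat}, extended to $O$-divisible groups in \cite[Appendix B]{LZZ}, the frame also gives sections $\bb_1,\dots,\bb_n$ that complete $\omega_\can$ to a basis of $\cH$ on the residue disc and satisfy, after scaling by a constant,
\begin{equation}\label{eq:katz}
\nabla\bb_i=0,\qquad\nabla\omega_\can=\sum_{i=1}^n\bb_i\otimes ds_i.
\end{equation}
Along $\fY_\infty$, the section $\bb_n$ is a constant vector coming from $A_0$, and the other basis vectors come from the universal abelian scheme of $Y$. The Kodaira--Spencer map therefore identifies $\cN$ with $\omega$ on $Y_C$ in such a way that $ds_n=\omega_\can$. Dividing by $(ds_n)^k$, we regard $N_H(O)$-invariant elements of $\sA_k$ as elements of $\sM=\rH^0(\fY_\infty,\Omega^{n-1})\widehat\otimes C$.

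Finally, dividing $\cG$ by $\LT[\varpi]$ defines an endomorphism $\Fr$ of $\fX_m$ and of $\fY_m$. On generic fibers it is a Hecke translation, with $\Fr^*=t^{-1}$, so it is overconvergent. In Serre--Tate coordinates it is $z_i\mapsto[\varpi]z_i$. If $q^d$ is the residue cardinality of $L$, then $\Fr^d$ reduces to the $q^d$-Frobenius. Indeed, the Frobenius isogeny of $A$ divided by that of $A_0$ respects the polarization and all level structures away from $\p$, and has kernel $\LT[\varpi^d]$ on $\cG$.

\subsection{The Lubin--Tate action}\label{ss:action}

For $n=1$, the next proposition is proved in \cite[\S2.3]{LZZ}.

\begin{proposition}\label{pr:action}
The formal group $\LT^n$ acts on $\fX_\infty$, with the following properties.
\begin{enumerate}
\item It acts on the completion at each closed point by translation of Serre--Tate coordinates. Its $O_C$-points act trivially on the special fiber.
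\item It commutes with Hecke translations away from $\p$. On forms, we have $\ang a\circ z=([a]z)\circ\ang a$ for $a\in O^\times$. The last factor commutes with $\GL_{n-1}(O)$.
\item There is an $O$-linear identification of its torsion subgroup with $N_G(F_\p)/N_G(O)$, under which that subgroup acts on the generic fiber by Hecke translations.
\end{enumerate}
The same holds for $\LT^{n-1}$, $\fY_\infty$ and $N_H$, apart from the assertion about the last factor.
\end{proposition}

\begin{proof}
Let $p$ be nilpotent in a ring $R$, and let $z\in\LT^n(R)$. Pushing out $O^n\to F_\p^n$ along $z\colon O^n\to\LT$ gives an extension of $(F_\p/O)^n$ by $\LT$. It is canonically trivial modulo the nilpotent ideal $I$ generated by the coordinates of $z$. Its Baer sum with a framed group $\cG$ is a framed group $z\cdot\cG$ that agrees with $\cG$ modulo $I$. The Serre--Tate theorem produces the abelian scheme $z\cdot A$ with its additional structures. This defines the action, and (1) and (2) follow from the construction.

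If $z$ is a torsion point over $O_C$, then its extension splits uniquely up to isogeny. We obtain a quasi-isogeny $\cG\to z\cdot\cG$ that is the identity on both graded pieces and on the special fiber. By Serre--Tate, it comes from a quasi-isogeny $A\to z\cdot A$ respecting all other structures. The two Tate modules then differ by the element $\pm z$ of $\Hom_O(O^n,\LT[\varpi^\infty])=N_G(F_\p)/N_G(O)$, with a universal sign. This proves (3).
\end{proof}

From now on, $\LT$ acts through the last factor. Let $z_b$ be the torsion point acting as $\ru(b)$, and put $\psi(b)=\nu(z_b)$. Let $\theta$ be the vector field on $\fX_\infty$, with coefficients in $C$, that generates the action and equals $\partial/\partial s_n$ on every residue disc. By (2), we have $\ang a\theta=a\theta\ang a$.

\subsection{Comparison of differential operators}\label{ss:operators}

The decomposition $A\times A_0$ gives a horizontal decomposition $\cH|_Y=\cH_Y\oplus\cH_0$, with $\cH_0$ of rank one. In characteristic zero, the projector onto $\cH_0$ extends uniquely to a horizontal endomorphism $\mathsf p$ of $\cH$ on the formal neighborhood of $Y$.

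\begin{definition}[Euler field]
The \emph{Euler field} $\fe$ is the vector field on the formal neighborhood of $Y$ that corresponds, under Kodaira--Spencer, to $\omega\to\cH\xrightarrow{\mathsf p}\cH\to\cH/\omega$.
\end{definition}

It is algebraic and invariant under $H(\dA^\infty)$. Suppose that near a point of $Y$ we have a horizontal basis $\bb_0,\dots,\bb_n$ of $\cH$ such that, along $Y$, the vector $\bb_n$ spans $\cH_0$ and the others span $\cH_Y$. Suppose that $\omega$ is spanned by $\bb_0+\sum s_i\bb_i$. Then the $s_i$ are local coordinates, $Y$ is given by $s_n=0$, and
\[\fe=s_n\partial,\qquad\partial=\partial/\partial s_n.\]
The standard coordinates on the complex ball are of this type. So are the logarithmic Serre--Tate coordinates, by \eqref{eq:katz} with $\bb_0=\omega_\can-\sum s_i\bb_i$.

Let $\xi$ be a $j$-form near $Y$, and write $\partial\con\xi=\sum_{l\geq0}s_n^l\xi_l$, where the $\xi_l$ are forms in $s_1,\dots,s_{n-1}$. Then
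\begin{equation}\label{eq:euler}
(\fe-1)(\fe-2)\cdots(\fe-k+1)(\fe\con\xi)
\end{equation}
is congruent to $(k-1)!\,s_n^k\xi_{k-1}$ modulo $s_n^{k+1}$. In particular, it vanishes to order $k$ along $Y$. We define $D_k\xi$ to be its image in $\Omega_Y^{j-1}\otimes\cN^k$. This definition involves no coordinates, and in any coordinates as above we have
\begin{equation}\label{eq:derivative}
D_k\xi=\bigl(\partial^{k-1}(\partial\con\xi)\bigr)\big|_Y\otimes(ds_n)^k.
\end{equation}

\subsection{The Mellin transform and its overconvergence}\label{ss:mellin}

By \cite[Theorems 2.3 and 3.6]{ST}, the map sending a distribution $\rho$ to the function $z\mapsto\rho(x\mapsto\nu([x]z))$ is a topological isomorphism from the space of locally $F_\p$-analytic distributions on $O$ onto the space of rigid functions on the open unit disc over $C$.

Let $\xi$ be a form on $\fX_\infty$ with coefficients in $C$. Then $(z\cdot\xi)|_{\fY_\infty}$ is a power series in $z$ with bounded coefficients. Hence it is the transform of a unique distribution $\rho_\xi$ on $O$ with values in forms on $\fY_\infty$. By construction,
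\begin{equation}\label{eq:rules}
\rho_\xi(1)=\xi|_{\fY_\infty},\qquad\rho_{\theta\xi}=x\rho_\xi,\qquad\rho_{\ru(b)\xi}=\psi(bx)\rho_\xi,\qquad\rho_{d\xi}=d\circ\rho_\xi.
\end{equation}
Put $\mu_\xi=\rho_{\theta\con\xi}$. If $\xi$ comes from a finite level, then \eqref{eq:derivative} gives
\begin{equation}\label{eq:moments}
\mu_\xi(x^{k-1})=D_k\xi\qquad(k\geq1).
\end{equation}
If $\xi$ is stable, then $\rho_\xi$ and $\mu_\xi$ are supported on $O^\times$ by \eqref{eq:rules}. In that case we put
\[\bM(\xi)=\mu_\xi(x^{-1}).\]

\begin{lem}\label{le:homotopy}
If $\gamma$ is a stable form, then $\gamma|_{\fY_\infty}=d\,\bM(\gamma)+\bM(d\gamma)$.
\end{lem}

\begin{proof}
Cartan's formula $\theta\gamma=d(\theta\con\gamma)+\theta\con d\gamma$ gives $x\rho_\gamma=d\circ\mu_\gamma+\mu_{d\gamma}$. All three distributions are supported on $O^\times$, so we may evaluate at $x^{-1}$.
\end{proof}

\begin{proposition}\label{pr:overconvergent}
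Let $m\geq1$, and let $\xi$ be a stable overconvergent form of any degree on $X_m^\dagger$. Then $\bM(\xi)$ is an overconvergent form on $Y_m^\dagger$.
\end{proposition}

\begin{proof}
Choose a multiple $w$ of $q-1$ such that $\Ha^{w/(q-1)}$ lifts to a section $h$ of $\omega^w$ on $\cY$. As a function on $\fY_\infty$, we have $h\equiv1\bmod\varpi_L$. Put $v=x^w/h$ for $x\in O^\times$. By \eqref{eq:moments},
\begin{equation}\label{eq:mahler}
g_j:=\mu_\xi\bigl(x^{-1}v(1-v)^j\bigr)=\sum_{l=0}^j(-1)^l\binom jl\frac{D_{w(l+1)}\xi}{h^{l+1}}.
\end{equation}
We estimate $g_j$ once from each side of this identity, and then combine the two estimates.

\emph{Step 1.} On each coset of $\varpi O$ in $O^\times$, the Gauss norm of $1-v$ is at most $|\varpi_L|$. The distribution $\mu_\xi$ is bounded on the Banach space of functions analytic on these cosets. Hence on the Igusa variety we have $|g_j|\ll|\varpi_L|^j$ and $\sum_jg_j=\bM(\xi)$.

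\emph{Step 2.} The Igusa variety is open and closed in $\{|h|=1\}$. So it has an affinoid strict neighborhood $Y'$ on which $h$ is invertible, in which it is cut out by $|h|=1$, and near whose image $\xi$ is defined. We claim that the norm of $D_k\xi$ on $Y'$ grows at most exponentially in $k$.

The claim is local on $Y'$ and \'etale local on $X$. Since $i$ is unramified, we may assume by Kiehl's tubular neighborhood theorem that $Y'$ has a neighborhood $Y'\times\{|s|\leq\delta\}$ in $X$. The projector $\mathsf p$ is given by the Taylor formula for the connection in the variable $s$, so it converges after we shrink $\delta$. Then $\fe$ is an analytic vector field on this affinoid, and acts on its forms as a bounded operator. The norm of \eqref{eq:euler} thus grows at most exponentially. Taking the coefficient of $s^k$ costs a factor $\delta^{-k}$, which proves the claim. By \eqref{eq:mahler}, the norm of $g_j$ on $Y'$ grows at most exponentially in $j$.

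\emph{Step 3.} Cover $Y'$ by finitely many affinoids on which $\omega$ has an integral trivialization. On one of them, choose a noetherian ring of definition containing $h$, and a finitely generated lattice $\mathcal F$ in the module of forms over $L$. The $h$-power torsion of $\mathcal F/\varpi_L$ is killed by some $h^{a_1}$. By induction, that of $\mathcal F/\varpi_L^N$ is killed by $h^{a_1N}$. This remains true after the flat base change to $O_C$, which we now make. Thus
\[g\in\mathcal F,\quad g\in\varpi_L^N\mathcal F\ang{1/h}\qquad\Longrightarrow\qquad h^{a_1N}g\in\varpi_L^N\mathcal F.\]
After scaling $\xi$, Steps 1 and 2 give an integer $a_2\geq0$ such that $\varpi_L^{a_2j}g_j\in\mathcal F$ and $g_j\in\varpi_L^j\mathcal F\ang{1/h}$ for all $j$. Taking $N=(a_2+1)j$, we find
\[h^{a_1(a_2+1)j}g_j\in\varpi_L^j\mathcal F.\]
Therefore $\sum_jg_j$ converges on the strict neighborhood $|h|^{a_1(a_2+1)}\geq|\varpi_L|^{1/2}$.
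\end{proof}

\section{Diagonal cycles and their logarithms}

Here we construct the extension \eqref{eq:extension} in \S\ref{ss:aj}, show in \S\ref{ss:primitive} how a primitive of $f$ splits it, and collect in \S\ref{ss:cohomology} what we need about the cohomology of the Igusa tower.

\subsection{The Abel--Jacobi extension}\label{ss:aj}

We use the following results of Colmez--Nizio\l\ \cite{CN1,CN2}. A smooth dagger variety $Z$ over $L$ has a geometric Hyodo--Kato complex, with Frobenius, monodromy and Galois action, whose extension of scalars to $C$ is quasi-isomorphic to the overconvergent de Rham complex. The complex and the quasi-isomorphism are functorial in $Z$, with values in derived $\infty$-categories. Linearizing the action, we regard the de Rham complex $\RG(Z)$ over $C$ as a functorial complex of Weil--Deligne representations. It has the following properties.
\begin{enumerate}
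\item If $Z$ is an affinoid acquiring good reduction over a finite extension, then $\rH^*(Z)$ is the rigid cohomology of the reduction, with its Frobenius and with the geometric action of inertia.
\item If $Z$ is proper, there is a natural period map on the level of complexes. It identifies $\rH^*(Z)$, with its Hodge filtration, with the filtered Weil--Deligne representation that Fontaine's functors attach to $p$-adic \'etale cohomology.
\end{enumerate}

Let $X$ and $Y$ be, for the moment, any smooth projective varieties over $L$ of dimensions $n$ and $n-1$. Let $c=\sum_jc_ji_j^*$ be a $C$-linear combination of pullbacks along morphisms $i_j\colon Y\to X$, and suppose that $c$ is zero on $\rH^*(X)$. Let $\bE_c$ be the $n$th cohomology of the fiber of $c\colon\RG(X)\to\RG(Y)$. It is an extension
\[0\to\rH^{n-1}(Y)\to\bE_c\to\rH^n(X)\to0.\]
To fix signs, we represent the fiber by pairs $(\xi,\xi')$ with differential $(d\xi,c\xi-d\xi')$, and embed $\rH^{n-1}(Y)$ by $\xi'\mapsto(0,-\xi')$. The lift $\tilde f\in\Fil^n\bE_c$ of a holomorphic $n$-form $f$ is the class of $(f,0)$.

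The corresponding combination of graphs is a null-homologous cycle on $Y\times X$. Under Poincar\'e duality, its continuous \'etale class is the morphism $c$ in the derived category of Galois modules. Hence the component of its Abel--Jacobi class in $\Ext^1(\rH^n(X),\rH^{n-1}(Y))$ is, up to the choice of a universal sign, the \'etale version of $\bE_c$; compare \cite[\S9]{Jan}. By (2) and the five lemma, Fontaine's functors carry this extension to $\bE_c$.

Return to the Shimura varieties, at a level fixing $f\in\pi$. By genericity, there is $T_G\in\dT_G$ that is the identity on $\pi$ and kills $\rH^j(X)$ for $j\neq n$. Likewise, there is $T_H\in\dT_H$ that is the identity on $\rH^{n-1}(Y)_\fm$ and kills $\rH^j(Y)$ for $j\neq n-1$. The correspondence $c=T_H\circ i^*\circ T_G$ is then zero on cohomology. It becomes a combination of pullbacks on a finite Galois cover of $Y$, obtained by shrinking the level outside $S$; we always pass to such a cover and descend by averaging.

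We define $\bE(f)$ by pulling $\bE_c$ back along the evaluation map $M_\pi\to\rH^n(X)$ at $f$, and projecting to the $\fm$-part. The Abel--Jacobi map is linear and commutes with correspondences. So the class of $\bE(f)$ is independent of $T_G$, $T_H$ and the level, and depends linearly and $H_S$-equivariantly on $f$. In particular, $f\mapsto\sP(f)$ is $H_S$-equivariant whenever it is defined.

\subsection{Logarithms and primitives}\label{ss:primitive}

\begin{proposition}\label{pr:primitive}
Let $X$, $Y$ and $c$ be as in the general construction above. Let $X^\dagger\subset X$ and $Y^\dagger\subset Y$ be affinoid subdomains, with their dagger structures, such that every $i_j$ maps $Y^\dagger$ to $X^\dagger$. Suppose that $c$ is also zero on $\rH^*(X^\dagger)$. Let $M\subset\rH^n(X)$ be a Weil--Deligne subrepresentation whose restriction to $X^\dagger$ vanishes.

Then $\res\colon\rH^{n-1}(Y)\to\rH^{n-1}(Y^\dagger)$ extends to a morphism of Weil--Deligne representations
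\[\widetilde\res\colon\bE_c|_M\to\rH^{n-1}(Y^\dagger)\]
with the following property. If $f\in M$ is a holomorphic $n$-form and $f=d\gamma$ on $X^\dagger$, then $\widetilde\res(\tilde f)=[c\gamma]$.
\end{proposition}

\begin{proof}
The fiber of $c\colon\RG(X^\dagger)\to\RG(Y^\dagger)$ gives an extension
\[0\to\rH^{n-1}(Y^\dagger)\to\bE_c^\dagger\to\rH^n(X^\dagger)\to0.\]
By functoriality, restriction is a morphism $\bE_c\to\bE_c^\dagger$ of extensions of Weil--Deligne representations. It sends $\bE_c|_M$ into $\rH^{n-1}(Y^\dagger)$, and this defines $\widetilde\res$. The differential of $(\gamma,0)$ is $(f,c\gamma)$. Hence $(f,0)$ is cohomologous to $(0,-c\gamma)$, which is the image of $[c\gamma]$.
\end{proof}

\subsection{Cohomology of the Igusa tower}\label{ss:cohomology}

\begin{lem}\label{le:igusa}
\leavevmode
\begin{enumerate}
\item The group $N_G(F_\p)$ acts trivially on $\bigcup_m\rH^*(X_m^\dagger)$, and $N_H(F_\p)$ acts trivially on $\bigcup_m\rH^*(Y_m^\dagger)$.
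\item For all $\eps$ outside a finite set depending only on $\pi$, every subquotient of the $\eps$-eigenspace of $\ang{O^\times}$ in $\rH^{n-1}(Y_m^\dagger)$ is non-exceptional.
\item If $\fm$ is generic, then restriction identifies $\rH^{n-1}(Y^\circ)_\fm$ with the part of Frobenius weight $n-1$ in $\rH^{n-1}(Y_0^\dagger)_\fm$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Proposition \ref{pr:action}, a given element acts on $\fX_m$ for large $m$, after a finite extension of scalars, and it is the identity on the special fiber. The action on rigid cohomology depends only on the action on the special fiber.

(2) The identification of $Y_m^\dagger$ with the generic fiber of $\fY_m$ depends only on a generator of the Tate module of $\LT$. So the inertia group of $L$ acts on the $\eps$-eigenspace by $\eps\circ\chi_{\LT}^{\pm1}$, where $\chi_{\LT}$ is the Lubin--Tate character. The image of inertia under $\chi_{\LT}$ is open in $O^\times$. Hence only finitely many $\eps$ give a character occurring in $M_\pi$. For the others, $\Hom$ and $\Ext^1$ vanish because inertia acts semisimply.

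(3) Let $\bar Y$ be the special fiber of $\cY$ and $D$ its non-ordinary locus. This is a smooth ample divisor, since $\Ha$ is a coordinate on the Lubin--Tate deformation space at each of its points. Consider the Gysin sequence in rigid cohomology
\[\rH^{n-3}(D)(-1)\to\rH^{n-1}(\bar Y)\to\rH^{n-1}(\bar Y\setminus D)\to\rH^{n-2}(D)(-1).\]
By the weak Lefschetz theorem, the image of the first map is $c_1(\omega)\cup\rH^{n-3}(\bar Y)$, which has no $\fm$-part. The second term is pure of weight $n-1$, and the last is pure of weight $n$.
\end{proof}

\section{Interpolation of periods}

We compute the archimedean local period in \S\ref{ss:archimedean} and study the one at $\p$ in \S\ref{ss:local}. The three main theorems are then proved in \S\ref{ss:proofs}.

\subsection{The archimedean integral}\label{ss:archimedean}

The Ichino--Ikeda formula for unitary groups is proved in \cite{BLZZ,BCZ}. For everywhere tempered $\pi$ and $\sigma$, and automorphic forms $\phi\in\pi$ and $\varphi\in\sigma$ that are spherical outside $S$, it reads
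\begin{multline}\label{eq:ii}
\Bigl|\int_{H(F)\backslash H(\dA)}\phi\,\overline\varphi\,\Bigr|^2
=\frac{c'_S}{2^{b(\pi,\sigma)}}\cdot\frac{L^S(1/2,\pi\times\sigma^\vee)}{L^S(1,\pi,\Ad)L^S(1,\sigma,\Ad)}\\
\times\int_{H(F_\infty)\times H_S}(h\phi,\phi)\overline{(h\varphi,\varphi)}\,dh,
\end{multline}
where $c'_S>0$ is independent of the representations.

\begin{proposition}\label{pr:archimedean}
For every $f\in\pi$ and $k\geq1$, the number $|(D_kf,\varphi)|^2$ is given by the expression in Theorem \ref{th:function}, with $I_S(f,\varphi)$ as its last factor.
\end{proposition}

\begin{proof}
Uniformize $X$ by the ball $\sum|w_i|^2<1$, and $Y$ by its section $w_n=0$. The automorphic form $\phi_f$ attached to $f$ sends $g$ to the value at the origin of $g^*f/(dw_n\wedge dw_1\wedge\dots\wedge dw_{n-1})$. Elements of $\sA_k$ are treated in the same way, using $dw_1\wedge\dots\wedge dw_{n-1}\otimes(dw_n)^k$. Let $Z$ be the element of the complexified Lie algebra that acts as $\partial/\partial w_n$. By \eqref{eq:derivative}, the automorphic form attached to $D_kf$ is the restriction to $H(\dA)$ of $\phi=Z^{k-1}\phi_f$.

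The element $Z$ is the raising operator of an $\mathfrak{sl}_2$-triple for which $\phi_f$ has lowest weight $n+1$. Therefore
\[(\phi,\phi)=\frac{(k-1)!\,(n+k-1)!}{n!}\,(\phi_f,\phi_f).\]
The commutator of $Z$ with a lowering operator of $H$ is a compact root vector, which commutes with $Z$ and kills $\phi_f$. So $\phi$ is a lowest weight vector for $\rU(n-1,1)$, of the same scalar type as $\varphi$, of weight $n+k$. The normalized archimedean matrix coefficients of $\phi$ and $\varphi$ thus coincide. Their squared absolute value at $h$ is $(1-|w|^2)^{n+k}$, where $w=h\cdot0$.

The invariant measure on the ball in $\dC^{n-1}$ is $(1-|w|^2)^{-n}dw$, and $\int(1-|w|^2)^kdw$ is a constant multiple of $k!/(n+k-1)!$. The archimedean contribution to \eqref{eq:ii} is therefore a constant multiple of $(k-1)!\,k!$.
\end{proof}

\subsection{Local periods at $\p$}\label{ss:local}

In this subsection, we write $G$, $H$, $M_H$ and $N_H$ for their groups of $F_\p$-points.

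\begin{lem}\label{le:euler}
Let $\pi_\p$ and $\sigma_\p$ be unramified and tempered, and let $f\in\pi_\p$ be spherical. Let $\lambda\neq0$ be a functional on $\sigma_\p$ that is invariant under $N_H$ and $M_H(O)$ and is an eigenvector of $t^{-1}$. Then its eigenvalue is $q^{(n-1)/2}\beta_0^{-1}$ for a Satake parameter $\beta_0$ of $\sigma_\p$, and
\[\lambda(Tf^\flat)=\mathcal E_\p\cdot\lambda(Tf)\qquad\text{for all }T\in\Hom_H(\pi_\p,\sigma_\p).\]
\end{lem}

\begin{proof}
Let $\delta$ be the modulus character of $M_HN_H$. The constituents of the Jacquet module of $\sigma_\p$ are the representations $\delta^{1/2}(\chi\otimes\sigma')$, where $\chi$ is unramified, $\beta_0=\chi(\varpi)$ is a Satake parameter of $\sigma_\p$, and $\sigma'$ is spherical with the remaining parameters. This gives the first claim.

The spherical Hecke algebra of $M_H$ is generated by $t^{\pm1}$ and the image of the spherical Hecke algebra of $H$. The latter acts on the $M_H(O)$-invariants of the Jacquet module by scalars. So the $M_H$-representation generated by $\lambda$ has a single spherical line. All its constituents are spherical, so it is irreducible. Thus $\lambda\circ T$ is the composite of the spherical functional with an element of
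\[\Hom_{M_HN_H}\bigl(\pi_\p,\delta^{1/2}(\chi\otimes\sigma')\bigr)=\Hom_H(\pi_\p,\sigma_\p).\]
This space has dimension at most one \cite{AGRS}, so it suffices to compute with one nonzero element.

Take the Whittaker model of $\pi_\p$ for the ordering $e_0,e_n,e_1,\dots,e_{n-1}$ of the basis. Then $\ru$ is the first simple root subgroup, and the Whittaker character is trivial on $N_H$. For $W'$ in the $\psi^{-1}$-Whittaker model of $\sigma'^\vee$, put
\[\cZ(f,W')=\int_{F_\p^\times}\int_{N\backslash\GL_{n-1}}W_f(\diag(a,1,g))\,W'(g)\,\chi(a)^{-1}|a|^{-\frac{n-1}2}|\det g|^{\frac12}\,dg\,d^\times a,\]
where $N$ is the upper unipotent subgroup. By the standard bound for tempered Whittaker functions, the integral converges absolutely. It defines an element of the space above.

Take $W_f$ and $W'$ spherical and normalized, and drop $W'$ from the notation. Put
\[\mathsf z=q^{-1/2}\beta_0^{-1},\qquad\mathsf y=q^{-1/2}(\beta_1,\dots,\beta_{n-1}).\]
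For $j\geq0$ and a partition $\tau$ with at most $n-1$ parts, let $\mathrm{ch}_{j,\tau}$ be the character of $\GL_{n+1}$ of highest weight $(j,0,-\tau_{n-1},\dots,-\tau_1)$, and let $\mathsf s_\tau$ be the Schur polynomial. Shintani's formula gives
\[\cZ(f)=\sum_{j,\tau}\mathsf z^j\,\mathrm{ch}_{j,\tau}(\alpha)\,\mathsf s_\tau(\mathsf y).\]
Replacing $f$ by $f^\flat$ restricts $a$ to $O^\times$, so $\cZ(f^\flat)$ is the part of this sum with $j=0$. By Pieri's rule,
\[\mathsf s_{(l)}(\alpha)\,\mathrm{ch}_{0,\tau}(\alpha)=\sum_{\tau'}\mathrm{ch}_{l-|\tau/\tau'|,\tau'}(\alpha),\]
where $\tau/\tau'$ runs over horizontal strips of size at most $l$. Multiply by $\mathsf z^l\mathsf s_\tau(\mathsf y)$ and sum over $l$ and $\tau$. For fixed $\tau'$, a second use of Pieri's rule gives $\sum_\tau\mathsf z^{|\tau/\tau'|}\mathsf s_\tau(\mathsf y)=\mathsf s_{\tau'}(\mathsf y)/\prod_j(1-\mathsf z\mathsf y_j)$. Hence
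\[\frac{\cZ(f^\flat)}{\prod_i(1-\mathsf z\alpha_i)}=\frac{\cZ(f)}{\prod_j(1-\mathsf z\mathsf y_j)}.\]
This says that $\cZ(f^\flat)=\mathcal E_\p\cZ(f)$. Finally, $\cZ(f^\flat)=\prod_{i,j}(1-\mathsf y_j/\alpha_i)^{-1}$ is nonzero, by Cauchy's identity.
\end{proof}

Applied to $T=D_k$, the lemma shows that the same factor $\mathcal E_\p$ appears at unramified points of positive weight. The next lemma shows that test vectors suffice when $\pi_\p$ is ramified.

\begin{lem}\label{le:test}
Let $K$ be a compact open subgroup of $\GL_{n-1}(O)\times\prod_{v\in S\setminus\{\p\}}H(F_v)$. Let $\lambda\neq0$ be a functional on $\pi$ that is invariant under $N_H$ and $K$, and satisfies $\lambda\circ\ang a=\chi(a)\lambda$ for a smooth character $\chi$ of $F_\p^\times$ with $|\iota\chi(\varpi)|>q^{-n/2}$. Put $\eps=\chi|_{O^\times}$. Then $\lambda(f_\eps)\neq0$ for some test vector $f$ fixed by $K$.
\end{lem}

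\begin{proof}
Since $\pi_\p$ is tempered, the eigenvalues of $t$ on its $N_G$-coinvariants have absolute value at most $q^{-n/2}$. So $\lambda$ is not invariant under $\ru(F_\p)$. If $\Av_j$ denotes averaging over $\ru(\varpi^jO)$, it follows that $\lambda\circ(\Av_j-\Av_{j-1})\neq0$ for some $j$. Conjugating by a power of $t$, we may take $j=0$. Now average over $N_H(O)$ and $K$, and project to the $\eps$-eigenspace of $\ang{O^\times}$. We obtain a stable vector $f'$ in that eigenspace with $\lambda(f')\neq0$. Then $f=f'_{\eps^{-1}}$ is a test vector, and $f_\eps=f'$.
\end{proof}

\subsection{Proof of main theorems}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{th:function}]
A test vector $f$ is fixed by some $K_{m,r}$, so it restricts to the Igusa tower. Put
\[\sL(f)(\kappa)=\mu_f\bigl(\kappa(x)x^{-1}\bigr).\]
This is rigid analytic on $\sW$, because $\mu_f$ is a locally analytic distribution on $O^\times$. Proposition \ref{pr:action}(2) gives $\ang a\mu_f(g(x))=a\,\mu_f(g(ax))$ for every locally analytic function $g$, so $\sL(f)(\kappa)$ has weight $\kappa$. By \eqref{eq:rules} we have $\mu_{f_\eps}=\eps\mu_f$. Together with \eqref{eq:moments}, this gives
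\begin{equation}\label{eq:values}
\sL(f)(x^k\eps)=D_k(f_\eps)\quad(k\geq1),\qquad\sL(f)(\eps)=\bM(f_\eps).
\end{equation}
Uniqueness holds because locally polynomial functions are dense among locally analytic ones. The last assertion is Proposition \ref{pr:archimedean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:formula}]
Choose $r>m\geq1$ such that $K_{m,r}$ fixes $f_\eps$, and work at this level. Then $\ru(\varpi^{-1}O)$ normalizes $K_{m,r}$ and preserves $X_m^\dagger$. The form $f_\eps$ is stable, so overconvergence follows from \eqref{eq:values} and Proposition \ref{pr:overconvergent}.

Let $\mathrm{pr}=1-q^{-1}\sum_{b\in\varpi^{-1}O/O}\ru(b)$ be the projector onto stable vectors. It is the identity on the image $M\subset\rH^n(X)$ of $M_\pi$ under evaluation at $f_\eps$. It is zero on $\rH^*(X_m^\dagger)$, by Lemma \ref{le:igusa}(1). So $M$ restricts to zero on $X_m^\dagger$. In particular, $f_\eps=d\gamma$ for an overconvergent $(n-1)$-form $\gamma$.

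Choose $T_G$ and $T_H$ as in \S\ref{ss:aj}, with $T_H$ also acting as the identity on the finite-dimensional space $\rH^{n-1}(Y_m^\dagger)_\fm$. Put
\[c=T_H\circ i^*\circ T_G\circ\mathrm{pr}.\]
All morphisms occurring in $c$ respect the Igusa varieties, and $c$ is zero on both $\rH^*(X)$ and $\rH^*(X_m^\dagger)$. Since $\mathrm{pr}$ is the identity on $M$, this correspondence still gives rise to $\bE(f_\eps)$. By Proposition \ref{pr:primitive}, the morphism $\ell\circ\widetilde\res$ extends $\ell\circ\res$ to $\bE(f_\eps)$. It is the only such extension, because $Q$ is non-exceptional. Hence
\[\sP(f_\eps,\ell\circ\res)=\ell[c\gamma]=\ell\bigl[\gamma'|_{Y_m^\dagger}\bigr],\qquad\text{where }\gamma'=T_G\,\mathrm{pr}\,\gamma.\]
The form $\gamma'$ is stable and overconvergent, and $d\gamma'=f_\eps$. By Lemma \ref{le:homotopy} and \eqref{eq:values},
\[\gamma'|_{Y_m^\dagger}=d\,\bM(\gamma')+\sL(f)(\eps).\]
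By Proposition \ref{pr:overconvergent}, the form $\bM(\gamma')$ is overconvergent. So $\gamma'|_{Y_m^\dagger}$ and $\sL(f)(\eps)$ have the same class in $\rH^{n-1}(Y_m^\dagger)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:good}]
As a representation of $H(F_\p)$, the space $\rH^{n-1}(Y)_\fm$ is a sum of copies of $\sigma_\p$. Its multiplicity space and $M_\pi$ can both be computed at levels of good reduction, so they are pure of weights $n-1$ and $n$. Thus the equivariant map $\sP\colon\pi\to\rH^{n-1}(Y)_\fm$ is defined.

Let $\ell\colon\rH^{n-1}(Y_m^\dagger)_\fm\to\rH^{n-1}(Y^\circ)_\fm$ be averaging over $M_H(O)$, followed by the projection given by Lemma \ref{le:igusa}(3). Define a functional $\lambda$ on $\rH^{n-1}(Y)_\fm$ by averaging over $N_H(O)$ and the tame level, and then applying $\eta\circ\ell\circ\res$ at a level $K_{m,r}$ fixing the resulting vector. It is invariant under $M_H(O)$, and under $N_H(F_\p)$ by Lemma \ref{le:igusa}(1). Since $\Fr^*=t^{-1}$, it is an eigenvector of $t^{-1}$ with the same eigenvalue as $\eta$. Its restriction to $\rH^{n-1}(Y^\circ)_\fm$ is $\eta$. Theorem \ref{th:formula} and Lemma \ref{le:euler} now give the form of the eigenvalue, and
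\[\eta\bigl[\sL(f^\flat)(\mathbf 1)\bigr]=\lambda(\sP(f^\flat))=\mathcal E_\p\cdot\lambda(\sP(f))=\mathcal E_\p\cdot\eta(\sP(f)).\]
The factor $\mathcal E_\p$ is finite and nonzero because $|\iota\alpha_i|=|\iota\beta_j|=1$.
\end{proof}

\section{Nonvanishing in Hida families}\label{s:hida}

In this last section we extract scalar-valued functions from $\sL(f)$ and prove Corollary \ref{co:nonvanishing}. We need Hida theory for the parabolic subgroup $M_HN_H$, with arbitrary level in $\GL_{n-1}$. We include a proof, along the lines of \cite{Hid}.

Fix a tame level and an open subgroup $J\subset\GL_{n-1}(O)$, and let $K$ be their product. Put $\Lambda=O_L[[O^\times]]$. Let $U_\p$ be the trace of $\Fr$ on differential forms. Since $\Fr^*ds_n=\varpi\,ds_n$, it acts on $\sA_k$ as $\varpi^k\sum_{u\in N_H(O)/N_H(\varpi O)}ut$.

\begin{proposition}\label{pr:hida}
\leavevmode
\begin{enumerate}
\item The projector $e=\lim_jU_\p^{j!}$ exists on $\sM^J$ and kills exact forms.
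\item There is a finite projective $\Lambda$-module $P$, with actions of $\dT_H$ and $U_\p$, such that the space of forms of weight $\kappa$ in $e\sM^J$ is $P\otimes_{\Lambda,\kappa}C$. The same holds for families of weights over affinoids in $\sW$.
\item For $k\gg0$, every form of weight $x^k$ in $e\sM^J$ belongs to $\sA_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The different of $[\varpi]\colon\LT\to\LT$ is generated by $\varpi$. So in Serre--Tate coordinates the trace of $\Fr$ on functions is divisible by $\varpi^{n-1}$, while $\Fr^*$ multiplies each invariant differential by $\varpi$. Hence $U_\p$ is integral on $(n-1)$-forms and divisible by $\varpi$ on $(n-2)$-forms. As it commutes with $d$, its powers tend to zero on exact forms.

Let $\fZ_m$ be the quotient of $\fY_\infty/J$ that is a torsor under $\Gamma_m=(O/\varpi^m)^\times$ over $\fZ_0=\fY_\infty/(O^\times\times J)$. Let $\Omega_m$ be its module of $(n-1)$-forms. Modulo $\varpi_L$, we have $U_\p^d(a^{q^d}g)=a\,U_\p^d(g)$ for every function $a$. Following Anderson \cite{And}, filter $\Omega_m/\varpi_L$ by degree, using generators of the coordinate ring and of the module. Then $U_\p^d$ sends elements of degree at most $N$ to elements of degree at most $N/q^d+N_0$, for a constant $N_0$. So every element is eventually mapped into a fixed finite subspace.

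It follows that $e$ exists on $\Omega_m$, and that $P_m=e\Omega_m$ is finite over $O_L$. This proves (1), by continuity. Since $\fZ_m\to\fZ_0$ is a torsor, $\Omega_m$ is flat over $O_L[\Gamma_m]$, and the trace identifies it with the coinvariants of $\Omega_{m+1}$. Thus $P=\varprojlim P_m$ is finite projective over $\Lambda$. Modulo any power of $p$, a weight or an affinoid family of weights factors through some $\Gamma_m$, and by flatness the norm map identifies its coinvariants with its eigenspace. This proves (2).

For (3), let $\cY'$ be the normalization of $\cY$ in a finite level of $Y$ that contains the generic fiber of $\fZ_0$ and whose forms are preserved by $U_\p$. Then $\fZ_0$ is open and closed in the ordinary locus of $\cY'$. Extend its sheaf $\Omega^{n-1}$ to an $O_L$-flat coherent sheaf on $\cY'$ with generic fiber $\Omega^{n-1}$. The finite space of ordinary forms of weight $x^k$ modulo $\varpi_L$ depends only on $k$ modulo $q-1$, and passing from $k$ to $k+q-1$ multiplies the corresponding sections by $\Ha$. So for $k\gg0$ these sections extend to the whole special fiber of $\cY'$. They then lift to $\cY'$, by Serre vanishing. Applying $e$ to the lifts gives classical forms, and these span by Nakayama's lemma.
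\end{proof}

\begin{definition}[Hida family]
A \emph{Hida family} consists of a domain $\mathbb I$ that is finite and torsion-free over a component of $\Lambda\otimes_{O_L}\overline\dQ_p$, together with a nonzero $\Lambda$-linear map $\boldsymbol\lambda\colon P\to\mathbb I$ that is an eigenvector of $\dT_H$ and $U_\p$ with eigenvalues in $\mathbb I$. A point $y\colon\mathbb I\to\overline\dQ_p$ has a weight $\kappa_y$ and an eigensystem $\fm_y$, and gives a functional $\lambda_y$ on ordinary forms of weight $\kappa_y$. A representation $\sigma\subset\sA_k$ is a \emph{member of weight $k$} if, for some $y$ of weight $x^k\eps$, the functional $\lambda_y\circ e$ is nonzero on some form of $\sigma$ that lies in $\sM^J$ and has weight $\kappa_y$.
\end{definition}

For a test vector $f$ fixed by $K$, we obtain the scalar-valued $p$-adic $L$-function
\[\sL(f,\boldsymbol\lambda)=\boldsymbol\lambda(e\sL(f))\in\mathbb I\otimes_{\Lambda\otimes\overline\dQ_p}\mathscr O(\sW).\]
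On the forms in $\sA_k$ of a given level, $\lambda_y\circ e$ is the Petersson product with a Hecke eigenform, which by (3) is nonzero if $k\gg0$, $\kappa_y=x^k$ and $\lambda_y\neq0$. So the values of $\sL(f,\boldsymbol\lambda)$ at generic points of positive weight are given by Theorem \ref{th:function}.

Suppose that $F_\p=\dQ_p$ and that $f$ is defined over $\overline\dQ_p$. Then $\mu_f$ is a bounded measure defined over a finite extension of $L$. Hence $e\sL(f)\in P\otimes\overline\dQ_p$ and $\sL(f,\boldsymbol\lambda)\in\mathbb I$.

\begin{proof}[Proof of Corollary \ref{co:nonvanishing}]
Let $\sigma$ be a member at the point $y_1$, of weight $x^k\eps_1$. For tempered representations, $\Hom_{H_S}(\pi,\sigma)\neq0$ implies that $I_S$ is not identically zero \cite{BP,SV}. So by Proposition \ref{pr:archimedean}, the projection of $D_k(\pi)$ to $\sigma$ is nonzero. By multiplicity one, the projection of $D_k(\pi)$ to the $\fm_{y_1}$-part of $\sA_k$ contains $\sigma$.

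Extend $\lambda_{y_1}\circ e$ to $\sA_k$ by averaging over $N_H(O)$ and $K$ and projecting to the $\eps_1$-eigenspace of $\ang{O^\times}$. It is an eigenvector of $U_\p$ with nonzero eigenvalue. Hence it factors through the $N_H(F_\p)$-coinvariants and is an eigenvector of $t$. That eigenvalue has absolute value $q^{-(n-1)/2}$, because $\sigma_\p$ is a tempered principal series. The composite of this functional with $D_k$ is nonzero, so Lemma \ref{le:test} gives a test vector $f$ with
\[\sL(f,\boldsymbol\lambda)(y_1)=\lambda_{y_1}\bigl(eD_k(f_{\eps_1})\bigr)\neq0.\]
Since $\pi$ is defined over $\overline\dQ_p$, we may take $f$ defined over that field. Then $\sL(f,\boldsymbol\lambda)$ is a nonzero element of the one-dimensional noetherian domain $\mathbb I$, and has finitely many zeros. Genericity at a fixed place is the nonvanishing of an element of $\mathbb I$, and it holds at $y_1$. So $\fm_y$ is generic for all but finitely many $y$.

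Let $y$ have weight $\eps$ of finite order, outside these two finite sets and with $\eps$ outside the finite set of Lemma \ref{le:igusa}(2). Let $\ell$ be the projection of $\rH^{n-1}(Y_m^\dagger)_{\fm_y}$ to its $\eps$-eigenspace $Q$. By Proposition \ref{pr:hida}(1), the functional $\lambda_y\circ e$, preceded by averaging over $J$, factors through $Q$. Theorem \ref{th:formula} gives
\[(\lambda_y\circ e)\bigl(\sP(f_\eps,\ell\circ\res)\bigr)=\sL(f,\boldsymbol\lambda)(y)\neq0.\]
So the filtered extension $\bE(f_\eps)$ for $\fm_y$ does not split. The Abel--Jacobi class is therefore nonzero, even after restriction to a decomposition group at $\fP$.
\end{proof}

\end{document}
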